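\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dvol}{dV}
\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator{\Conf}{Conf}
\newcommand{\defn}[1]{{\boldmath\bfseries#1}}
\newcommand{\sff}{I\!I}
\newcommand{\tfsff}{\mathring{\sff}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\lp}{\langle}
\newcommand{\rp}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Gap theorems for minimal submanifolds]{A Michael--Simon inequality with remainder and gap theorems for minimal submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n \geq 2$. We prove that a compact minimal submanifold $\Sigma^n$ of a round unit sphere is either totally geodesic or satisfies
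\[ \mathrm{Vol}(\Sigma) > \frac{26}{25}\,\mathrm{Vol}(S^n). \]
Consequently, the density threshold in Allard's regularity theorem can be chosen independently of the dimension and the codimension. The proof rests on a logarithmic Michael--Simon inequality whose remainder involves the full second fundamental form. We also prove the sharp bound $-\Delta + |I\!I|^2 \geq n$ on every compact embedded minimal hypersurface of $S^{n+1}$ other than an equator. As applications, we prove Perdomo's conjecture on the average of $|I\!I|^2$, and we show in every dimension that the Clifford hypersurfaces are the only compact embedded minimal hypersurfaces of index $n+3$.
\end{abstract}

\maketitle

\section{Introduction}

The sharp \defn{$L^2$-Michael--Simon inequality} of Case and Mengesha~\cite{CM} asserts that
\begin{equation}
\label{eqn:case-mengesha}
\int_\Sigma \Bigl( |\nabla u|^2 + \frac{n(n-2)}{4}|H|^2u^2 \Bigr) \dvol \geq \frac{n(n-2)}{4}\Vol(S^n)^{\frac2n} \left( \int_\Sigma |u|^{\frac{2n}{n-2}} \dvol \right)^{\frac{n-2}{n}}
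\end{equation}
for every isometric immersion $j \colon \Sigma^n \to \bR^N$, $n\geq3$, and every $u \in C_c^\infty(\Sigma)$. Here $H := \frac1n \tr\sff$. Their proof reduces Inequality~\eqref{eqn:case-mengesha} to the fact that great spheres have the least volume among minimal submanifolds of a sphere. As a consequence, they show that round spheres minimize several Willmore-type energies.

This paper concerns the next level: how far from a great sphere must any other minimal submanifold be? For hypersurfaces, the expected extremals are the \defn{Clifford hypersurfaces}
\[
C_{k,n-k} := S^k\Bigl(\sqrt{\tfrac kn}\Bigr) \times S^{n-k}\Bigl(\sqrt{\tfrac{n-k}n}\Bigr) \subset S^{n+1}, \qquad 1 \leq k \leq n-1 .
\]
Among nonequatorial compact embedded minimal hypersurfaces, it is conjectured that they realize the least volume, the least average of $|\sff|^2$, and the least Morse index. The statement about volume is the \defn{Solomon--Yau conjecture}; see~\cite{IW,GL}. Marques and Neves~\cite{MN} proved it for $n=2$ in their resolution of the Willmore conjecture.

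In general, Allard's theorem~\cite{Allard} implies that a compact minimal submanifold $\Sigma^n \subset S^N$ which is not totally geodesic has volume at least $(1+\varepsilon_{n,N})\Vol(S^n)$. Cheng, Li, and Yau~\cite{CLY} found an explicit value of $\varepsilon_{n,N}$. In fixed codimension it tends rapidly to zero as $n \to \infty$. Better bounds are known under additional hypotheses. Ge and Li~\cite{GL} treated immersions with self-intersections, as well as hypersurfaces of constant scalar curvature. Ilmanen and White~\cite{IW} obtained the factor $\sqrt2$ for links of topologically nontrivial area-minimizing hypercones, and Bernstein and Wang~\cite{BW2} removed the minimizing hypothesis in low dimensions.

Our first main result is a gap that is uniform in the dimension and the codimension and requires no additional hypothesis.

\begin{theorem}
\label{thm:volume-gap}
Let $j \colon \Sigma^n \to S^N$, $n \geq 2$, be a minimal isometric immersion of a compact manifold. If $j$ is not totally geodesic, then
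\[
\Vol(\Sigma) > \frac{26}{25}\Vol(S^n) .
\]
\end{theorem}

Throughout, manifolds are connected and have no boundary, and $\Delta := \divergence \nabla$. We do not claim that $26/25$ is optimal. The Clifford hypersurfaces show, as $n\to\infty$, that the best universal constant is at most $\sqrt2$.

Theorem~\ref{thm:volume-gap} makes the threshold in Allard's theorem universal.

\begin{corollary}
\label{cor:allard}
Let $V$ be a stationary integral varifold, of any dimension, in an open subset of $\bR^N$. Then the density of $V$ at each singular point is greater than $26/25$.
\end{corollary}

Our method also applies to the \defn{entropy} of Colding and Minicozzi~\cite{CoM},
\[
\lambda(\Sigma) := \sup_{x_0 \in \bR^N,\, s>0} (2\pi s)^{-\frac n2}\int_\Sigma e^{-\frac{|x-x_0|^2}{2s}} \dvol .
\]
Compact hypersurfaces have entropy at least that of the round sphere~\cite{CIMW,BW1,Zhu}. We obtain a uniform bound in all codimensions.

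\begin{theorem}
\label{thm:entropy}
Every compact immersed submanifold $\Sigma^n$ of $\bR^N$, $n\geq2$, satisfies $\lambda(\Sigma) > 26/25$.
\end{theorem}

Both theorems come from a Michael--Simon inequality that detects the full second fundamental form. One cannot expect a quadratic remainder: Case and Mengesha~\cite[Theorem~1.9]{CM} showed that Inequality~\eqref{eqn:case-mengesha} fails if any positive multiple of $\int |\tfsff|^2u^2$ is subtracted from its left-hand side. However, the logarithmic form of the inequality admits a remainder of logarithmic growth. Let $w$ be a standard normal random variable and set
\begin{equation}
\label{eqn:psi}
h(t) := (1+t)e^{-t}, \qquad \psi(b) := -\log \bE\, h(b|w|) .
\end{equation}
The function $\psi$ is increasing on $[0,\infty)$. It satisfies $\psi(b) \sim b^2/2$ as $b \to 0$ and $\psi(b) \sim \log b$ as $b \to \infty$.

\begin{theorem}
\label{thm:remainder}
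Let $j \colon \Sigma^n \to \bR^N$ be an isometric immersion and let $s>0$. Then
\begin{multline}
\label{eqn:remainder}
\int_\Sigma u^2\Bigl( \log u^2 + \psi\bigl(\sqrt s\,|\sff|\bigr) \Bigr) \dvol + n + \frac n2\log(2\pi s) \\
\leq 2s\int_\Sigma \Bigl( |\nabla u|^2 + \frac{n^2}{4}|H|^2u^2 \Bigr) \dvol
\end{multline}
for all $u \in C_c^\infty(\Sigma)$ with $\int u^2 \dvol = 1$.
\end{theorem}

Without the term $\psi$, this is Brendle's sharp logarithmic Sobolev inequality~\cite{BrendleLog}, which improved one of Ecker~\cite{Ecker}. We follow Brendle's proof, but retain the deficit in the arithmetic-geometric mean inequality and average it over each normal space. For related refinements of Jacobian estimates, see~\cite{KLR}.

The point of Theorem~\ref{thm:remainder} is that $\psi$ depends on neither $n$ nor $N$. Applied to a Gaussian, it shows that curvature forces the Gaussian density ratio to grow. As in White's regularity theorem~\cite{White}, we center the Gaussian at a point of maximal curvature. Simons' inequality, whose nonlinear term also has a dimension-free coefficient, then keeps the Gaussian average of $|\sff|$ large over a definite range of scales. This replaces the compactness step in White's argument.

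Our second main result settles the conjectures about $|\sff|^2$ and the index. On a minimal hypersurface of $S^{n+1}$, the conformally invariant operators studied in~\cite[Section~5]{CM} take the form
\[
L_\varepsilon = -\Delta + \frac{n(n-2)}{4} + \varepsilon|\sff|^2 .
\]
The \defn{Jacobi operator} is $L_{-1} - \frac{n(n+2)}{4}$, and the \defn{index} is the number of its negative eigenvalues. We show that its companion $L_1 - \frac{n(n+2)}{4}$ is nonnegative.

\begin{theorem}
\label{thm:spectral}
Let $\Sigma^n \subset S^{n+1}$, $n \geq 2$, be a compact embedded minimal hypersurface which is not an equator. Then
\begin{equation}
\label{eqn:spectral}
\int_\Sigma \bigl( |\nabla u|^2 + |\sff|^2u^2 \bigr) \dvol \geq n\int_\Sigma u^2 \dvol
\end{equation}
for all $u \in W^{1,2}(\Sigma)$.
\end{theorem}

Inequality~\eqref{eqn:spectral} is sharp, since $|\sff|^2=n$ on a Clifford hypersurface. Its proof uses the two-point functions introduced by Andrews~\cite{Andrews} and used by Brendle~\cite{BrendleLawson} to prove the Lawson conjecture. The differential inequality we need for the curvature of the largest ball on one side of $\Sigma$ is the elliptic counterpart of one due to Brendle~\cite{BrendleInscribed}. Our observation is that the gradient terms from the two sides combine, so that the reciprocal of the sum of the two curvatures is a supersolution of a linear equation.

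Theorem~\ref{thm:spectral} has two notable consequences. The first was conjectured by Perdomo~\cite{PerdomoTwo}, who proved it for hypersurfaces with two principal curvatures.

\begin{corollary}
\label{cor:perdomo}
Let $\Sigma^n \subset S^{n+1}$, $n \geq 2$, be a compact embedded minimal hypersurface which is not an equator. Then
\[
\int_\Sigma |\sff|^2 \dvol \geq n\Vol(\Sigma) ,
\]
with equality if and only if $\Sigma$ is congruent to a Clifford hypersurface.
\end{corollary}

For the second, recall that equators have index $1$ and Clifford hypersurfaces have index $n+3$.

\begin{corollary}
\label{cor:index}
Let $\Sigma^n \subset S^{n+1}$, $n \geq 2$, be a compact embedded minimal hypersurface which is congruent to neither an equator nor a Clifford hypersurface. Then the second eigenvalue of its Jacobi operator is less than $-n$, and its index is at least $n+4$.
\end{corollary}

When $n=2$, the index bound is Urbano's theorem~\cite{Urbano}, which is a key ingredient in~\cite{MN}. In higher dimensions it was known under constant scalar curvature~\cite{GBD} and under symmetry assumptions~\cite{PerdomoLow}. The deduction of Corollary~\ref{cor:index} from Corollary~\ref{cor:perdomo} is a conformal balancing argument, for which see Perdomo~\cite{PerdomoAverage}.

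We do not prove the Solomon--Yau conjecture in general. We do prove it when the scalar curvature is constant, by optimizing the Jacobian on each normal line exactly.

\begin{theorem}
\label{thm:solomon-yau}
Let $j \colon \Sigma^n \to S^{n+1}$, $n \geq 2$, be a minimal isometric immersion of a compact manifold with $|\sff|^2 \geq n$ everywhere. Then
\[
\Vol(\Sigma) \geq \min_{1 \leq k \leq n-1} \Vol(C_{k,n-k}) .
\]
In particular, this holds if $\Sigma$ has constant scalar curvature and $j$ is not totally geodesic.
\end{theorem}

The remaining sections are arranged as follows.

In Section~\ref{sec:remainder}, we prove Theorem~\ref{thm:remainder}.

In Section~\ref{sec:volume}, we combine it with the monotonicity formula to prove Theorems~\ref{thm:volume-gap} and~\ref{thm:entropy}.

In Section~\ref{sec:spectral}, we prove Theorem~\ref{thm:spectral}.

In Section~\ref{sec:applications}, we deduce Corollaries~\ref{cor:allard}, \ref{cor:perdomo}, and~\ref{cor:index}.

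In Section~\ref{sec:optimal}, we prove Theorem~\ref{thm:solomon-yau}.

\section{The Michael--Simon inequality with remainder}
\label{sec:remainder}

This section contains the proof of Theorem~\ref{thm:remainder}. Norms of matrices and linear maps are Hilbert--Schmidt norms, and $h$ and $\psi$ are as in Equation~\eqref{eqn:psi}. Note that
\begin{equation}
\label{eqn:h-derivatives}
\frac{d}{dq}h(\sqrt q) = -\frac12e^{-\sqrt q}, \qquad \frac{d}{dq}\log h(\sqrt q) = -\frac{1}{2(1+\sqrt q)} .
\end{equation}
Hence both $h(\sqrt q)$ and $\log h(\sqrt q)$ are convex functions of $q \geq 0$.

We begin with a quantitative arithmetic-geometric mean inequality.

\begin{lemma}
\label{lem:am-gm}
If $M$ is a nonnegative symmetric $n \times n$ matrix, then
\[
\det M \leq e^{\tr M - n}\,h(|M-I|) .
\]
\end{lemma}

\begin{proof}
If $\mu \geq 0$, then $\mu e^{1-\mu} \leq h(|\mu-1|)$. This is an equality when $\mu \geq 1$, and it follows from the inequality $(1-t)e^t \leq (1+t)e^{-t}$ when $\mu = 1-t \leq 1$. Since $\log h(\sqrt q)$ is convex and vanishes at $q=0$, it is superadditive. Therefore the eigenvalues $\mu_i$ of $M$ satisfy
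\[
e^{n - \tr M}\det M = \prod_i \mu_ie^{1-\mu_i} \leq \prod_i h(|\mu_i-1|) \leq h(|M-I|) . \qedhere
\]
\end{proof}

Next we average the extra factor against a Gaussian.

\begin{lemma}
\label{lem:fiber}
Let $T \colon E \to F$ be a linear map of Euclidean spaces, let $B \in F$, and let $z$ be a standard Gaussian vector in $E$. Then
\[
\bE\,h(|B - Tz|) \leq e^{-\psi(|T|)} .
\]
\end{lemma}

\begin{proof}
Since $h$ is decreasing and log-concave, Pr\'ekopa's theorem implies that the function $B \mapsto \bE\,h(|B-Tz|)$ is log-concave. It is also even, so it is largest at $B=0$.

We may assume that $T \neq 0$. In a suitable orthonormal basis of $E$ we have $|Tz|^2 = \sum_\alpha \theta_\alpha|T|^2z_\alpha^2$, where $\theta_\alpha \geq 0$ and $\sum\theta_\alpha = 1$. The convexity of $h(\sqrt q)$ gives
\[
\bE\,h(|Tz|) \leq \sum_\alpha \theta_\alpha\,\bE\,h(|T||z_\alpha|) = e^{-\psi(|T|)} . \qedhere
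\]
\end{proof}

These two lemmas sharpen the Alexandrov--Bakelman--Pucci estimate.

\begin{proposition}
\label{prop:abp}
Let $j \colon \Sigma^n \to \bR^N$ be an isometric immersion of a compact manifold. If $v \in C^\infty(\Sigma)$, then
\[
\int_\Sigma \exp\Bigl( \Delta v - n - \frac12|\nabla v|^2 + \frac{n^2}{2}|H|^2 - \psi(|\sff|) \Bigr) \dvol \geq (2\pi)^{\frac n2} .
\]
\end{proposition}

\begin{proof}
On the normal bundle of $j$, define
\[
\Phi(x,z) := \nabla v(x) + z, \qquad M(x,z) := \nabla^2v(x) - \lp \sff_x, z \rp .
\]
The Jacobian of $\Phi$ is $\det M$. Let $\xi \in \bR^N$ and let $x$ minimize $v - \lp j,\xi \rp$. The first and second derivative tests show that $\xi = \Phi(x,\xi^\perp)$ and $M(x,\xi^\perp) \geq 0$. Thus $\Phi$ maps $\{M \geq 0\}$ onto $\bR^N$. The area formula yields
\begin{equation}
\label{eqn:area-formula}
(2\pi)^{\frac N2} \leq \int_\Sigma e^{-\frac12|\nabla v|^2} \int_{\{z \,:\, M(x,z) \geq 0\}} e^{-\frac12|z|^2}\det M(x,z) \,dz \dvol(x) .
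\end{equation}

Since $\tr M = \Delta v - n\lp H,z \rp$, Lemma~\ref{lem:am-gm} implies that
\[
e^{-\frac12|z|^2}\det M \leq e^{\Delta v - n + \frac{n^2}2|H|^2}\,e^{-\frac12|z+nH|^2}\,h(|M-I|)
\]
wherever $M \geq 0$. Set $z' := z + nH$. Then $M - I = B - \lp \sff,z' \rp$, where $B$ depends only on $x$. The linear map $z' \mapsto \lp \sff,z' \rp$ has norm $|\sff|$. By Lemma~\ref{lem:fiber}, the inner integral in Inequality~\eqref{eqn:area-formula} is at most
\[
(2\pi)^{\frac{N-n}{2}}\exp\Bigl( \Delta v - n + \frac{n^2}2|H|^2 - \psi(|\sff|) \Bigr) . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:remainder}]
By scaling, we may take $s=1$.

Assume first that $\Sigma$ is compact. Let $f>0$ be smooth with $\int f \dvol = 1$, and set
\[
G := \log f + \psi(|\sff|) + n + \frac n2\log(2\pi) - \frac12|\nabla\log f|^2 - \frac{n^2}{2}|H|^2 .
\]
We claim that $c := \int fG \dvol \leq 0$. Since $\Sigma$ is connected, there is a smooth solution $v$ of $\divergence(f\nabla v) = f(G-c)$. Then
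\[
\Delta v = G - c - \lp \nabla\log f, \nabla v \rp \leq G - c + \frac12|\nabla\log f|^2 + \frac12|\nabla v|^2 .
\]
Hence the integrand in Proposition~\ref{prop:abp} is at most $(2\pi)^{n/2}e^{-c}f$. This proves the claim. Now take $f = (u^2+\varepsilon)/(1+\varepsilon\Vol(\Sigma))$, so that $f|\nabla\log f|^2 \leq 4|\nabla u|^2$. Letting $\varepsilon \to 0$ gives Inequality~\eqref{eqn:remainder}.

Assume now that $\Sigma$ is noncompact. Pick $\chi \in C^\infty(\Sigma)$ which equals $1$ on a connected neighborhood $U$ of the support of $u$, is negative outside a compact set, and has $0$ as a regular value. Each component of $\{ (x,t) \in \Sigma\times\bR : t^2 = \chi(x) \}$ is a compact immersed submanifold of $\bR^{N+1}$, and one of them contains the translate $U \times \{1\}$ of $U$. Apply the compact case to that component.
\end{proof}

We need one explicit lower bound for $\psi$.

\begin{lemma}
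\label{lem:psi-bound}
If $b \geq 0$, then $\psi(b) \geq \frac15\min\{b,1\} - \frac{3}{100}$.
\end{lemma}

\begin{proof}
As $\psi$ is increasing, we may assume that $b \leq 1$. We have $\bE w^2 = 1$ and $\bE|w|^3 = 2\sqrt{2/\pi} < 8/5$. Jensen's inequality therefore gives
\[
-\frac{d}{dt}\bE\,h(t|w|) = t\,\bE\bigl( w^2e^{-t|w|} \bigr) \geq te^{-8t/5} =: \omega(t) .
\]
Since $-\log x \geq 1-x$, it follows that
\[
\psi(b) \geq \int_0^b \omega(t)\,dt \geq \frac b5 - \int_0^1 \Bigl( \frac15 - \omega(t) \Bigr)_+ dt .
\]
The function $\omega$ is concave on $[0,1]$, and
\[
\omega(0) = 0, \qquad \omega(0.18) > 0.134, \qquad \omega(0.36) > 0.2, \qquad \omega(1) > 0.2 .
\]
Comparing $\omega$ with the piecewise linear function through these lower bounds shows that the last integral is at most $0.18\,(0.133+0.033) < 0.03$.
\end{proof}

\section{The volume gap}
\label{sec:volume}

We now apply Theorem~\ref{thm:remainder} to Gaussians. Let $(\Sigma_s)_{s\in[0,1]}$ be a family of $m$-dimensional immersed submanifolds of Euclidean space of one of the following two types:
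\begin{enumerate}
\item $\Sigma_s$ is the slice at time $t=-s/2$ of a smooth compact mean curvature flow;
\item $\Sigma_s$ is, for every $s$, the cone with vertex removed over a fixed compact minimal submanifold of a sphere, and $m \geq 3$.
\end{enumerate}
Fix a point of $\Sigma_0$ with image $x_0$, and set
\[
X := x - x_0, \qquad \gamma := (2\pi s)^{-\frac m2}e^{-\frac{|X|^2}{2s}}, \qquad \Theta(s) := \int_{\Sigma_s}\gamma \dvol .
\]
Huisken's monotonicity formula~\cite{Huisken}, in its weighted form, states that
\begin{equation}
\label{eqn:huisken}
\frac{d}{ds}\int_{\Sigma_s} a\gamma \dvol = \int_{\Sigma_s} \Bigl( \partial_sa + \frac12\Delta a + \frac12\Bigl| mH + \frac{X^\perp}{s} \Bigr|^2a \Bigr)\gamma \dvol .
\end{equation}
On a cone we use this only for $a=1$ and for bounded functions vanishing to infinite order at the vertex. In both cases the vertex contributes no boundary term. Note that $\Theta$ is nondecreasing and that $\Theta(0^+)$ is a positive integer.

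\begin{lemma}
\label{lem:growth}
For every $s \in (0,1]$,
\[
\frac{d}{ds}\bigl( s\log\Theta \bigr) \geq \frac1\Theta\int_{\Sigma_s} \psi\bigl(\sqrt s\,|\sff|\bigr)\gamma \dvol .
\]
\end{lemma}

\begin{proof}
Let $\bE_s$ denote integration against the probability measure $\Theta^{-1}\gamma\dvol$. Apply Theorem~\ref{thm:remainder} with $u^2 = \gamma/\Theta$. On a cone this is justified by cutting off, because $\gamma$ decays rapidly and the vertex has zero capacity. We obtain
\[
\bE_s\,\psi\bigl(\sqrt s\,|\sff|\bigr) \leq \log\Theta - m + \bE_s\Bigl( \frac{|X|^2 + |X^\top|^2}{2s} + \frac s2|mH|^2 \Bigr) .
\]
The first variation formula for the vector field $\gamma X$ reads
\[
m = \bE_s\Bigl( \frac{|X^\top|^2}{s} - \lp mH,X \rp \Bigr) .
\]
Combining these two facts and using Equation~\eqref{eqn:huisken} with $a=1$ yields
\[
\bE_s\,\psi\bigl(\sqrt s\,|\sff|\bigr) \leq \log\Theta + \frac s2\,\bE_s\Bigl| mH + \frac{X^\perp}s \Bigr|^2 = \log\Theta + s\frac{\Theta'}{\Theta} . \qedhere
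\]
\end{proof}

Thus a lower bound on the Gaussian average of the curvature produces a gap.

\begin{proposition}
\label{prop:criterion}
Suppose that
\begin{equation}
\label{eqn:criterion}
\int_{\Sigma_s} \min\bigl\{ \sqrt s\,|\sff|, 1 \bigr\}\,\gamma \dvol \geq \sqrt s\,e^{-33s/32}
\end{equation}
for all $s \in (0,1]$. Then $\Theta(1) > 26/25$.
\end{proposition}

\begin{proof}
Set $\beta := 33/32$. Since $e^{-t}$ is bounded below by its cubic Taylor polynomial,
\[
\int_0^1 \sqrt s\,e^{-\beta s}\,ds \geq \frac23 - \frac{2\beta}5 + \frac{\beta^2}7 - \frac{\beta^3}{27} > 0.365 .
\]
Integrate Lemma~\ref{lem:growth} over $(0,1]$. Using Lemma~\ref{lem:psi-bound} and the monotonicity of $\Theta$, we find that
\[
\log\Theta(1) \geq \frac{0.073}{\Theta(1)} - 0.03 .
\]
If $\Theta(1) \leq 1.04$, then the left-hand side is less than $0.04$ and the right-hand side is greater than $0.04$, which is impossible.
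\end{proof}

To verify Inequality~\eqref{eqn:criterion}, we use Simons' inequality~\cite{Simons} with the constant found by A.-M.\ Li and J.\ Li~\cite{LiLi}: a minimal submanifold $\Sigma^n$ of a unit sphere satisfies
\begin{equation}
\label{eqn:simons}
\frac12\Delta|\sff|^2 \geq |\nabla\sff|^2 + n|\sff|^2 - \frac32|\sff|^4 .
\end{equation}
The corresponding inequality for Euclidean mean curvature flow of any codimension~\cite{AB} is
\begin{equation}
\label{eqn:simons-flow}
\frac12(\partial_t - \Delta)|\sff|^2 \leq -|\nabla\sff|^2 + \frac32|\sff|^4 .
\end{equation}
The case of a compact flow is the simpler one.

\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
Evolve $\Sigma$ by mean curvature flow. The curvature becomes unbounded in finite time. Hence there are times $t_0$, arbitrarily close to the singular time, at which the maximum of $|\sff|$ over $\Sigma \times [0,t_0]$ is attained. Choosing such a time sufficiently late and rescaling parabolically, we obtain a family of type~(1) with $|\sff| \leq 1$ everywhere and $|\sff|=1$ at some point of $\Sigma_0$. Center the Gaussian at this point.

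By Inequality~\eqref{eqn:simons-flow} and Kato's inequality, the function $a := e^{3s/4}(|\sff|^2+\varepsilon)^{1/2}$ satisfies $\partial_sa + \frac12\Delta a \geq 0$. Integrating Equation~\eqref{eqn:huisken} and letting $\varepsilon \to 0$ gives
\[
\int_{\Sigma_s} |\sff|\,\gamma \dvol \geq e^{-3s/4} .
\]
Since $\sqrt s\,|\sff| \leq 1$, Proposition~\ref{prop:criterion} yields $\lambda(\Sigma_1) > 26/25$. The conclusion follows because entropy is scale invariant and nonincreasing along the flow.
\end{proof}

The curvature of a cone is unbounded near its vertex, so in that case we damp it by a radial factor.

\begin{proof}[Proof of Theorem~\ref{thm:volume-gap}]
Let $\sigma$ be the norm of the second fundamental form of $j$, and let $p \in \Sigma$ be a point where $\sigma$ attains its maximum $R>0$. Evaluating Inequality~\eqref{eqn:simons} at $p$ shows that $R^2 \geq \frac23n \geq \frac43$. Together with Kato's inequality, Inequality~\eqref{eqn:simons} also gives
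\begin{equation}
\label{eqn:sigma}
\Delta_\Sigma\sigma \geq \Bigl( n - \frac32R^2 \Bigr)\sigma
\end{equation}
in the sense of distributions.

Let $C$ be the cone over $j$ in $\bR^{N+1}$, with radial coordinate $\rho$. It has dimension $m=n+1 \geq 3$, and $|\sff_C| = \sigma/\rho$. Center the Gaussian at $x_0 := R\,j(p)$, where $|\sff_C| = 1$. Fix $s_1 \in (0,1]$. For $s \in [0,s_1]$, define
\[
q := \Bigl( \frac{3}{16}s_1 + \frac{27}{32}(s_1-s) \Bigr)\frac{R^2}{\rho^2}, \qquad a := \frac\sigma\rho\,e^{-q} .
\]
Recall that $\rho^2\Delta_C = (\rho\partial_\rho)^2 + (n-1)\rho\partial_\rho + \Delta_\Sigma$. Since $\rho\partial_\rho\log(\rho^{-1}e^{-q}) = 2q-1$ and $\rho\partial_\rho q = -2q$, Inequality~\eqref{eqn:sigma} implies that
\begin{align*}
\rho^2\Delta_Ca & \geq \Bigl( -4q + (2q-1)^2 + (n-1)(2q-1) + n - \frac32R^2 \Bigr)a \\
& = \Bigl( 4q^2 + (2n-10)q + 2 - \frac32R^2 \Bigr)a .
\end{align*}
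As $n \geq 2$, we have
\[
4q^2 + (2n-10)q + 2 \geq 4q^2 - 6q + 2 \geq -\frac14 \geq -\frac{3}{16}R^2 .
\]
Hence $\Delta_Ca \geq -\frac{27}{16}R^2\rho^{-2}a$. On the other hand, $\partial_sa = \frac{27}{32}R^2\rho^{-2}a$. Therefore $\partial_sa + \frac12\Delta_Ca \geq 0$ in the sense of distributions, and Equation~\eqref{eqn:huisken} gives
\[
\int_C a\gamma \dvol \Big|_{s=s_1} \geq a\big|_{s=0}(R,p) = e^{-33s_1/32} .
\]
When $s=s_1$, we have both $\sqrt{s_1}\,a \leq \sqrt{s_1}\,|\sff_C|$ and
\[
\sqrt{s_1}\,a \leq \sup_{t>0}\,te^{-3t^2/16} = \sqrt{\frac{8}{3e}} < 1 .
\]
This proves Inequality~\eqref{eqn:criterion} at $s=s_1$. By Proposition~\ref{prop:criterion} and the monotonicity of $\Theta$,
\[
\frac{26}{25} < \Theta(1) \leq \lim_{s\to\infty}\Theta(s) = \frac{\Vol(\Sigma)}{\Vol(S^n)} . \qedhere
\]
\end{proof}

\section{The spectral gap}
\label{sec:spectral}

Throughout this section, $\Sigma^n \subset S^{n+1}$ is a compact embedded minimal hypersurface other than an equator. Choose a unit normal $\nu$ and regard $\sff$ as scalar-valued. Thus $d\nu(e_i) = -\kappa_ie_i$ for a principal direction $e_i$ with principal curvature $\kappa_i$. Minimality gives
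\begin{equation}
\label{eqn:identities}
\Delta x = -nx, \qquad \Delta\nu = -|\sff|^2\nu, \qquad \Delta\sff = (n-|\sff|^2)\sff .
\end{equation}

For distinct $x,y \in \Sigma$, set
\[
Z(x,y) := \frac{\lp \nu(x),y \rp}{1 - \lp x,y \rp} .
\]
This is the principal curvature of the round hypersphere which is tangent to $\Sigma$ at $x$ and passes through $y$. If $v \in T_x\Sigma$ is a unit vector, then Taylor expansion gives
\begin{equation}
\label{eqn:taylor}
Z\bigl(x,\exp_x(tv)\bigr) = \sff(v,v) + \frac t3\nabla\sff(v,v,v) + O(t^2)
\end{equation}
uniformly in $(x,v)$. Since $\Sigma$ is embedded, $Z$ therefore extends continuously to the compactification of $\{ x \neq y \}$ by the unit tangent bundle. It follows that
\[
k_+(x) := \sup_{y \neq x}Z(x,y), \qquad k_-(x) := \inf_{y \neq x}Z(x,y)
\]
are finite and continuous, and that $k_- \leq \kappa_i \leq k_+$.

Set $K := k_+ - k_-$. If $K(x)=0$, then minimality forces $k_\pm(x)=0$, and so $\Sigma$ is the equator orthogonal to $\nu(x)$. Hence $K>0$.

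The functions $k_\pm$ need not be smooth, so we work with barriers.

\begin{lemma}
\label{lem:barrier}
Let $p \in \Sigma$, set $k := k_+(p)$, and let $\{e_i\}$ be an orthonormal basis of principal directions at $p$. There are real numbers $b_1,\dotsc,b_n$ and a smooth function $\zeta \leq k_+$, defined near $p$, such that at $p$
\begin{equation}
\label{eqn:barrier}
\zeta = k, \qquad \nabla_i\zeta = (k-\kappa_i)b_i, \qquad \Delta\zeta = (n-|\sff|^2)k + 2\sum_i(k-\kappa_i)b_i^2 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Case 1: $k = Z(p,q)$ for some $q \neq p$.}
Set
\[
\delta := 1 - \lp p,q \rp, \qquad b_i := \delta^{-1}\lp e_i,q \rp, \qquad \xi := \nu(p) + kp .
\]
We differentiate the identity
\begin{equation}
\label{eqn:z-identity}
\bigl(1 - \lp x,y \rp\bigr)Z(x,y) = \lp \nu(x),y \rp
\end{equation}
at $(p,q)$. Since $\nabla_yZ=0$ there, $\xi$ is orthogonal to $T_q\Sigma$. It is also orthogonal to $T_p\Sigma$, and $\lp \xi,p \rp = k = \lp \xi,q \rp$. Consequently, the reflection $\tau$ of $\bR^{n+2}$ which interchanges $p$ and $q$ fixes $\xi$. It therefore maps $T_p\Sigma = \{p,\xi\}^\perp$ onto $\{q,\xi\}^\perp = T_q\Sigma$. The vectors
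\[
f_i := \tau e_i = e_i + b_i(p-q)
\]
thus form an orthonormal basis of $T_q\Sigma$, and
\[
\lp e_i,f_i \rp = 1 - \delta b_i^2, \qquad \lp p,f_i \rp = \delta b_i .
\]

Use the normal coordinates $x^i$ at $p$ and $y^i$ at $q$ determined by $\{e_i\}$ and $\{f_i\}$. Differentiating Equation~\eqref{eqn:z-identity} once in $x$ gives
\[
\partial_{x^i}Z = (k-\kappa_i)b_i .
\]
Applying the two Laplacians and using Equation~\eqref{eqn:identities} gives
\begin{align*}
\delta\,\Delta_xZ & = -|\sff|^2\delta k - n(1-\delta)k + 2\delta\sum_i(k-\kappa_i)b_i^2 , \\
\delta\,\Delta_yZ & = -n\delta k - n(1-\delta)k = -nk .
\end{align*}
Finally, the mixed derivatives satisfy
\[
\delta\,\partial_{x^i}\partial_{y^i}Z = (k-\kappa_i)\lp e_i,f_i \rp + \lp p,f_i \rp\,\partial_{x^i}Z = k-\kappa_i .
\]
Define $\zeta(\exp_pv) := Z(\exp_pv,\exp_q\tau v)$. Then $\zeta \leq k_+$, and the first two identities in Equation~\eqref{eqn:barrier} hold. Since $\sum\kappa_i=0$, at $p$ we have
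\[
\Delta\zeta = \Delta_xZ + \Delta_yZ + 2\sum_i\partial_{x^i}\partial_{y^i}Z = (n-|\sff|^2)k + 2\sum_i(k-\kappa_i)b_i^2 .
\]

\emph{Case 2: the supremum defining $k_+(p)$ is not attained.}
Then $k$ is the largest principal curvature at $p$, say $k=\kappa_1$. Let $V$ be the corresponding eigenspace. Since $Z(p,\cdot) \leq k$, Equation~\eqref{eqn:taylor}, used for both signs of $t$, shows that $\nabla\sff(v,v,v)=0$ for all $v \in V$. By the Codazzi equation, $\nabla\sff$ is totally symmetric, so it vanishes on $V \times V \times V$. In particular, $\nabla_i\sff_{11}=0$ whenever $\kappa_i=k$. We may therefore choose $b_i$ with
\[
\nabla_i\sff_{11} = \nabla_1\sff_{1i} = (k-\kappa_i)b_i, \qquad b_1=0 .
\]
Extend $\{e_i\}$ by parallel transport along geodesics from $p$, let $x^i$ be the associated normal coordinates, and set
\[
E := e_1 + x^1\sum_ib_ie_i, \qquad \zeta := \frac{\sff(E,E)}{|E|^2} \leq k_+ .
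\]
Then
\[
\zeta = \sff_{11} + 2x^1\sum_ib_i\sff_{1i} - (x^1)^2\sum_i(k-\kappa_i)b_i^2 + O(|x|^3) .
\]
Hence, at $p$, we have $\nabla_i\zeta = \nabla_i\sff_{11}$ and
\[
\Delta\zeta = (\Delta\sff)_{11} + 4\sum_ib_i\nabla_1\sff_{1i} - 2\sum_i(k-\kappa_i)b_i^2 .
\]
Equation~\eqref{eqn:barrier} now follows from Equation~\eqref{eqn:identities}.
\end{proof}

Adding the barriers for the two sides of $\Sigma$ eliminates the individual principal curvatures.

\begin{proposition}
\label{prop:supersolution}
For each $p \in \Sigma$ there is a smooth function $W \geq 1/K$, defined near $p$, such that at $p$
\[
W = \frac1K, \qquad \Delta W \leq (|\sff|^2-n)W .
\]
\end{proposition}

\begin{proof}
Replacing $\nu$ by $-\nu$ replaces $k_+$ by $-k_-$ and $\kappa_i$ by $-\kappa_i$. Apply Lemma~\ref{lem:barrier} for both choices of normal, and let $\eta$ be the sum of the two barriers. Then $\eta \leq K$, with equality at $p$. Moreover, there are numbers $b_i,c_i$ such that at $p$
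\begin{align*}
\nabla_i\eta & = (k_+-\kappa_i)b_i + (\kappa_i-k_-)c_i , \\
\Delta\eta & = (n-|\sff|^2)K + 2\sum_i\bigl( (k_+-\kappa_i)b_i^2 + (\kappa_i-k_-)c_i^2 \bigr) .
\end{align*}
The weights $k_+-\kappa_i$ and $\kappa_i-k_-$ are nonnegative and sum to $K$. By the Cauchy--Schwarz inequality,
\[
\Delta\eta \geq (n-|\sff|^2)\eta + \frac{2|\nabla\eta|^2}{\eta}
\]
at $p$. Thus $W := 1/\eta$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
Let $\mu$ be the lowest eigenvalue of $-\Delta+|\sff|^2$, and let $\phi>0$ be a corresponding eigenfunction. Since $K$ is continuous and positive, we may normalize $\phi$ so that $\phi \leq 1/K$ with equality at some point $p$. Let $W$ be as in Proposition~\ref{prop:supersolution}. Then $W-\phi$ has a local minimum equal to zero at $p$. Hence, at $p$,
\[
(|\sff|^2-\mu)\phi = \Delta\phi \leq \Delta W \leq (|\sff|^2-n)\phi .
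\]
Therefore $\mu \geq n$.
\end{proof}

\section{Applications}
\label{sec:applications}

We begin with the application of the volume gap to regularity theory. The standard facts about varifolds used below can be found in~\cite{Simon}.

\begin{proof}[Proof of Corollary~\ref{cor:allard}]
By Allard's theorem, points of density one are regular. It thus suffices to show that a nonzero stationary integral $m$-dimensional cone $C$ whose density at the vertex is at most $26/25$ is a plane of multiplicity one. We argue by induction on $m$.

If $m=1$, then the density is half the number of rays, counted with multiplicity. Stationarity forces $C$ to be a line.

Let $m \geq 2$. At a nonzero point of the support of $C$, the density is at most $26/25$ and every tangent cone splits off a line. By the inductive hypothesis, the density at that point is one. The link of $C$ is therefore a smooth compact minimal submanifold of multiplicity one. Each of its components has volume at least $\Vol(S^{m-1})$, so there is only one component. If $m=2$, it is a great circle. If $m \geq 3$, it is a great sphere by Theorem~\ref{thm:volume-gap}.
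\end{proof}

We turn to the applications of the spectral gap.

\begin{proof}[Proof of Corollary~\ref{cor:perdomo}]
Take $u=1$ in Theorem~\ref{thm:spectral}. If equality holds, then $1$ is an eigenfunction of $-\Delta+|\sff|^2$ with eigenvalue $n$, so $|\sff|^2=n$ everywhere. By a theorem of Chern, do Carmo, and Kobayashi~\cite{CDK} and of Lawson~\cite{Lawson}, this property characterizes the Clifford hypersurfaces among compact embedded minimal hypersurfaces.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:index}]
Let $\mu_1 < \mu_2 \leq \dotsb$ be the eigenvalues of $-\Delta-|\sff|^2$, so that the Jacobi operator has eigenvalues $\mu_i-n$. Let $\phi>0$ be a first eigenfunction. By the balancing lemma of Hersch and Li--Yau~\cite{LY} (see also~\cite[Lemma~3.1]{CM}), there is a $\Phi \in \Conf(S^{n+1})$ such that $\int_\Sigma \phi\,\Phi \dvol = 0$.

Let $g$ be the metric of $\Sigma$, and write the metric induced by $\Phi|_\Sigma$ as $e^{2\Upsilon}g$. Using the components of $\Phi$ as test functions gives
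\begin{equation}
\label{eqn:hersch}
\mu_2\Vol(\Sigma) \leq \int_\Sigma \bigl( ne^{2\Upsilon} - |\sff|^2 \bigr) \dvol .
\end{equation}
We estimate the first term as in El Soufi and Ilias~\cite{EI}. By the Gauss equation, the extrinsic $Q$-curvature of a hypersurface of $S^{n+1}$ is
\[
Q = \frac n2\bigl(1+|H|^2\bigr) = \frac{\mathrm{Scal} + |\tfsff|^2}{2(n-1)} .
\]
Thus $Q=n/2$ for $\Sigma$, while the corresponding quantity $\widehat Q$ for $\Phi|_\Sigma$ is at least $n/2$. The transformation law of the scalar curvature and the conformal invariance of $|\tfsff|^2g$ imply that
\[
e^{2\Upsilon}\widehat Q = Q - \Delta\Upsilon - \frac{n-2}{2}|\nabla\Upsilon|^2 .
\]
Integrating yields $\int e^{2\Upsilon}\dvol \leq \Vol(\Sigma)$. Inequality~\eqref{eqn:hersch} and Corollary~\ref{cor:perdomo} now give
\[
\mu_2\Vol(\Sigma) \leq \int_\Sigma \bigl( n-|\sff|^2 \bigr)\dvol < 0 .
\]
This is the first assertion.

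By Equation~\eqref{eqn:identities}, the functions $\lp \nu,a \rp$, $a \in \bR^{n+2}$, lie in the kernel of $-\Delta-|\sff|^2$. Suppose that one of them vanishes identically for some $a \neq 0$. Then $\ell := \lp x,a \rp$ is not identically zero and satisfies $\nabla^2\ell = -\ell g$. By Obata's theorem, $\Sigma$ has constant sectional curvature one. The Gauss equation then gives $\sff=0$, a contradiction.

Hence the kernel has dimension at least $n+2$. Since $\mu_1,\mu_2<0$, we conclude that $\mu_{n+4} \leq 0$. The index is therefore at least $n+4$.
\end{proof}

\section{The optimal volume gap for constant scalar curvature}
\label{sec:optimal}

We conclude by proving Theorem~\ref{thm:solomon-yau}. Let $\kappa \in \bR^n$ satisfy $\sum\kappa_i=0$. Define
\[
P_\kappa(t) := \prod_{i=1}^n(1-\kappa_it)_+, \qquad J(\kappa) := \int_{\bR}P_\kappa(t)\,(1+t^2)^{-\frac{n+2}{2}}\,dt .
\]
The function $P_\kappa$ is log-concave, and it attains its maximum value $1$ at $t=0$. Hence $J$ is continuous, and $J(r\kappa)$ is nonincreasing in $r \geq 0$. Moreover, $J(-\kappa)=J(\kappa)$.

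\begin{lemma}
\label{lem:two-values}
The maximum of $J$ on $\{ \sum\kappa_i=0,\ \sum\kappa_i^2 \geq n \}$ is attained at the vector of principal curvatures of a Clifford hypersurface.
\end{lemma}

\begin{proof}
By monotonicity, it suffices to maximize over the compact set on which $\sum\kappa_i=0$ and $\sum\kappa_i^2=n$. Up to sign and order, the points of this set with only two distinct entries are the principal curvature vectors of the Clifford hypersurfaces.

Among the maximizers, choose one for which $\sum\kappa_i^3$ is largest. Suppose that it has three distinct entries $\kappa_1,\kappa_2,\kappa_3$. Set $c(r) := \prod_{i=1}^3(r-\kappa_i)$, and let $r_-<r_+$ be the critical points of $c$. For small $|\varepsilon|$, define $\kappa(\varepsilon)$ by replacing $\kappa_1,\kappa_2,\kappa_3$ with the three real roots of $c-\varepsilon$. This preserves $\sum\kappa_i$ and $\sum\kappa_i^2$, and it increases $\sum\kappa_i^3$ by $3\varepsilon$.

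For $t \neq 0$, we have
\[
\prod_{i=1}^3\bigl(1-\kappa_i(\varepsilon)t\bigr)_+ = \bigl( t^3(c(1/t)-\varepsilon) \bigr)_+\,\mathbf{1}_D(t) ,
\]
where $D := \{ t>0 : 1/t>r_+ \} \cup \{ t<0 : 1/t<r_- \}$ does not depend on $\varepsilon$. Therefore $J(\kappa(\varepsilon))$ is convex in $\varepsilon$. It has an interior maximum at $\varepsilon=0$, so it is constant. Taking $\varepsilon>0$ contradicts the choice of maximizer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:solomon-yau}]
We use the tube argument of Heintze and Karcher~\cite{HK}. Let $y \in S^{n+1}$ and let $x \in \Sigma$ maximize $\lp j,y \rp$. Then $y = j(x)\cos\theta + \nu(x)\sin\theta$ for a local unit normal $\nu$, and $\cos\theta - \kappa_i\sin\theta \geq 0$ for every $i$. Summing over $i$ shows that we may take $|\theta| \leq \pi/2$.

The Jacobian of the normal exponential map is $\prod_i(\cos\theta-\kappa_i\sin\theta)$. The area formula and the substitution $t=\tan\theta$ therefore give
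\[
\Vol(S^{n+1}) \leq \int_\Sigma J(\kappa) \dvol .
\]
Equality holds for $C_{k,n-k}$, because its parallel hypersurfaces foliate the complement of its two focal spheres. Hence $J = \Vol(S^{n+1})/\Vol(C_{k,n-k})$ at its principal curvatures. Lemma~\ref{lem:two-values} now yields
\[
\Vol(S^{n+1}) \leq \Vol(\Sigma)\,\frac{\Vol(S^{n+1})}{\min_k\Vol(C_{k,n-k})} .
\]

Finally, if $\Sigma$ has constant scalar curvature, then $|\sff|$ is constant by the Gauss equation. The last identity in Equation~\eqref{eqn:identities} then gives $(|\sff|^2-n)|\sff|^2 = |\nabla\sff|^2$. Thus $|\sff|^2 \geq n$ unless $j$ is totally geodesic.
\end{proof}

\end{document}
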